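\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,textwidth=5.6in,textheight=8.3in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\numberwithin{equation}{section}
\title[Random matrices between unconditional spaces]{Random matrices with independent entries between unconditional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine, up to absolute constants, the expected norm of a random matrix with independent centered entries acting between any two spaces with $1$-unconditional bases. For Gaussian matrices from $\ell_p$ to $\ell_q$ we deduce the Adamczak--Prochno--Strzelecka--Strzelecki estimate with the optimal dependence on $p$ and $q$, for all exponents. For Rademacher matrices we deduce the Lata\l a--\'Swi\k atkowski conjecture on the spectral norm and its extension to $p\le2\le q$.
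\end{abstract}
\maketitle

\section{Introduction}
Chevet's inequality \cite{Ch} gives the order of the mean norm of a standard Gaussian matrix between any two normed spaces. For independent Gaussian entries with unequal variances, progress has been made one range of spaces at a time. The spectral norm was determined by Lata\l a, van Handel and Youssef \cite{LVHY}, following \cite{BvH,vH}. Conjectural formulas for the $\ell_p\to\ell_q$ norm were proposed by Gu\'edon, Hinrichs, Litvak and Prochno \cite{GHLP} for $p\le2\le q$, and by Adamczak, Prochno, Strzelecka and Strzelecki \cite{APSS} in general. Lata\l a and Strzelecka \cite{LS} proved the first. Pellegrino and Teixeira \cite{PT} recently completed the proof of the second. The constants in \cite{LS,PT} depend on $p$ and $q$. For $p\le2\le q$ their correct order is the subject of \cite[Conjecture~5]{LS}, of which Bednorz, Martynek and Meller \cite{BMM} have given a candidate proof.

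Random signs behave differently, as Seginer \cite{Se} observed. Lata\l a and \'Swi\k atkowski \cite{LSw} proved a lower bound for the spectral norm of a weighted sign matrix and conjectured that it can be reversed. Lata\l a \cite{La} confirmed this for weights in $\{0,1\}$, and for general weights up to a factor $\log\log\log n$; see Meller \cite{Me} for other distributions. The corresponding conjecture for $p\le2\le q$ is stated in \cite[Section~1.1]{LS}.

Let $E=(\R^n,\norm{\cdot}_E)$ and $F=(\R^m,\norm{\cdot}_F)$ be \emph{unconditional}, meaning that their norms are invariant under changes of signs of coordinates. We write $B_E$ for the unit ball and $B_p$ for the unit ball of $\ell_p$. The exponent conjugate to $p$ is $p'$, and $\Log t=\log\max\{t,e\}$. The letters $g$ and $\eps$, with indices, denote independent standard Gaussian and Rademacher variables, and $\gamma_t=\norm{g}_{L_t}$. For $A=(a_{ij})\in\R^{m\times n}$ put $G_A=(a_{ij}g_{ij})$, and let $\circ$ denote the entrywise product. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, are absolute unless they carry subscripts.

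For $t\ge0$ and a finite real vector $b$ let
\begin{equation}\label{Kdef}
\begin{split}
 K(t,b)&=\inf\{\norm{b'}_1+t\norm{b''}_2:\ b=b'+b''\}\\
 &=\sup\{\langle b,\zeta\rangle:\ \norm{\zeta}_\infty\le1,\ \norm{\zeta}_2\le t\}.
\end{split}
\end{equation}
Put $\sigma_i(x)=\norm{(a_{ij}x_j)_j}_2$ and
\begin{align*}
 \Gamma_1(A)&=\E\sup_{x\in B_E}\norm{\big(g_i\,\sigma_i(x)\big)_{i\le m}}_F,\\
 \widetilde\Gamma_1(A)&=\E\sup_{x\in B_E}\norm{\big(K(|g_i|,(a_{ij}x_j)_j)\big)_{i\le m}}_F .
\end{align*}
Let $\Gamma_2(A)$ and $\widetilde\Gamma_2(A)$ be the same quantities for $A^t:F^*\to E^*$. Each of the four involves only one random variable per row, or one per column.

\begin{theorem}\label{main}
Let $E$ and $F$ be unconditional.
\begin{enumerate}
\item[(i)] For every real matrix $A$,
\[
 \E\norm{G_A}_{E\to F}\asymp\Gamma_1(A)+\Gamma_2(A),\qquad
 \E\norm{A\circ\eps}_{E\to F}\asymp\widetilde\Gamma_1(A)+\widetilde\Gamma_2(A).
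\]
\item[(ii)] For every random matrix $X$ with independent centered entries,
\[
 \E\norm{X}_{E\to F}\asymp\E\big(\widetilde\Gamma_1(X)+\widetilde\Gamma_2(X)\big).
\]
\end{enumerate}
The constants do not depend on the dimensions, the norms or the distributions.
\end{theorem}

When all $a_{ij}=1$, the Gaussian statement is Chevet's formula. The process behind $\Gamma_1$ appears, together with an additional term, in van Handel's bound for the spectral norm \cite[Theorem~4.1]{vH}. Related row and column lengths are used in \cite{BMM}.

Now let $E=\ell_p^n$ and $F=\ell_q^m$. Put $D_1(A)=\sup_{x\in B_p}\norm{(\sigma_i(x))_i}_q$, and let $D_2(A)$ be the same quantity for $A^t:\ell_{q'}\to\ell_{p'}$. Every column has $\ell_q$ norm at most $D_1$ and every row has $\ell_{p'}$ norm at most $D_2$. For $p\le2\le q$ these bounds are attained. Set
\[
 b_j=\sup_{y\in B_{q'}}\norm{(a_{ij}y_i)_i}_2,\qquad d_i=\sup_{x\in B_p}\sigma_i(x),\qquad
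 \mathcal L(u)=\max_j u_j^*\sqrt{\log(j+1)},
\]
where $u^*$ is the nonincreasing rearrangement of $u$, and
\[
 L_{p,q}(A)=\begin{cases}
 \E\max_{i,j}|a_{ij}g_{ij}|,&p\le2\le q,\\
 \mathcal L(b),&p\le q<2,\\
 \mathcal L(d),&2<p\le q,\\
 0,&q<p.\end{cases}
\]
The main theorem of \cite{PT} states that $\E\norm{G_A}_{p\to q}\asymp_{p,q}D_1+D_2+L_{p,q}$. The lower bound, due to \cite{APSS}, holds with an absolute constant; see \cite[Section~1]{PT}. We obtain the upper bound with optimal constants.

\begin{theorem}\label{sharp}
If $1\le q<p\le\infty$ and $1/s=1/q-1/p$, then
\begin{equation}\label{below}
 \E\norm{G_A}_{p\to q}\lesssim\sqrt s\,\big(D_1(A)+D_2(A)\big).
\end{equation}
If $1\le p\le q\le\infty$, then
\begin{equation}\label{above}
 \E\norm{G_A}_{p\to q}\lesssim\sqrt{q\wedge\Log m}\,D_1(A)+\sqrt{p'\wedge\Log n}\,D_2(A)+L_{p,q}(A).
\end{equation}
\end{theorem}

The factors $\sqrt s$, $\sqrt q$ and $\sqrt{p'}$ have the right order for every pair of exponents for which they are finite. Indeed, if $q<p$ and $A$ is the identity, then $\norm{G_A}_{p\to q}=\norm{(g_{jj})_j}_s$ and $D_1=D_2=n^{1/s}$. The ratio of the mean norm to $D_1$ tends to $\gamma_s\asymp\sqrt s$. If $p\le q<\infty$ and $A$ is a single column of $m$ ones, then $D_1=m^{1/q}$, the terms $D_2$ and $L_{p,q}$ are $o(D_1)$, and the ratio tends to $\gamma_q$. A single row gives $\gamma_{p'}$. For $p\le2\le q$, inequality \eqref{above} is \cite[Conjecture~5]{LS}. Our proof is independent of \cite{BMM} and of \cite{PT}.

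Call the rows and columns of $A$ its \emph{lines}, and put
\[
 R_{p,q}(A)=\max_{k\ge0}\ \min_{|S|\le k}\ \sup_{x\in B_p,\,y\in B_{q'}}
 \Big\|\sum_{i,j\notin S}a_{ij}\eps_{ij}x_jy_i\Big\|_{L_{\Log k}},
\]
where $S$ ranges over sets of lines. In \cite{LSw,LS} the same indices are deleted from the rows and the columns. This changes $D_1+R_{p,q}$ by at most an absolute factor.

\begin{theorem}\label{signs}
If $1\le p\le2\le q\le\infty$, then
\[
 \E\norm{A\circ\eps}_{p\to q}\asymp_{p,q}D_1(A)+D_2(A)+R_{p,q}(A).
\]
In particular, the conjecture of Lata\l a and \'Swi\k atkowski is true.
\end{theorem}

In the regions $p\le q<2$ and $2<p\le q$, Theorem~\ref{main} still gives the order of $\E\norm{A\circ\eps}_{p\to q}$, but we have not reduced it to an expression in $D_1$, $D_2$ and $R_{p,q}$.

The upper bounds in Theorem~\ref{main} are cases of an inequality for multilinear polynomials of any degree, Proposition~\ref{poly}. (For the Euclidean injective norm of Gaussian tensors, see Boedihardjo \cite{Bo} and the two-sided bounds of Dai and Wang \cite{DW}.) Its proof has two ingredients. Lemma~\ref{cover} bounds the entropy of the set of arrays $(a_{ij}x_jy_i)$ in terms of their row and column lengths alone. Lemma~\ref{estimate} locates, at each scale, the rows and columns that matter. The telescoping of penalized maxima in that lemma is modelled on Zadik's proof of the majorizing measure theorem \cite{Za}; see also \cite{vH2,LZ}. The observation of a set through its union with a random set comes from the proof of the spread lemma in \cite{MNSZ}. Theorems~\ref{sharp} and~\ref{signs} are then proved by evaluating $\Gamma_1$ and $\widetilde\Gamma_1$. The first evaluation is an energy increment argument. The second counts connected configurations, as in \cite{La}, by a tree expansion of Koteck\'y--Preiss type \cite{KP}.

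\section{Proof of Theorem \ref{main}}
\subsection{Notation and standard estimates}
The function $K(t,b)$ is nondecreasing in $t$, and
\begin{equation}\label{Kprop}
 \min\{1,t\}\norm b_2\le K(t,b)\le t\norm b_2,\qquad K(\lambda t,b)\le\lambda K(t,b)\quad(\lambda\ge1).
\end{equation}
For random variables with finitely many values, $H$, $I$ and $D$ denote entropy, mutual information and relative entropy. We use the chain rules and the following facts (see \cite[Chapter~4]{BLM}). First, $I(\xi;Y'\mid Y)\le H(Y'\mid Y)$. Second, if $Q_Y$ is a probability measure depending only on $Y$, then
\begin{equation}\label{reference}
 H(Y'\mid Y)\le\E\log\frac1{Q_Y(Y')},\qquad I(\xi;Y'\mid Y)\le\E\,D(P_{Y'\mid\xi,Y}\,\|\,Q_Y).
\end{equation}
Third, if $\xi'$ is a copy of $\xi$ independent of $Y$, the Gibbs variational principle gives
\begin{equation}\label{gibbs}
 \E f(\xi,Y)\le I(\xi;Y)+\E\log\E_{\xi'}e^{f(\xi',Y)}.
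\end{equation}

Let $V$ be a finite set and $\mathcal E$ a finite family of nonempty subsets of $V$, repetitions allowed, with real coefficients $(a_e)_{e\in\mathcal E}$. For $x\in\R^V$ and $v\in V$ put
\[
 z_e(x)=a_e\prod_{v\in e}x_v,\qquad z(x)=(z_e(x))_{e\in\mathcal E},\qquad z^v(x)=(z_e(x))_{e\ni v},
\]
and $u_v(x)=\norm{z^v(x)}_2$.

\begin{proposition}\label{poly}
For every nonempty bounded $T\subset\R^V$,
\[
 \E\sup_{x\in T}\sum_e\eps_ez_e(x)\lesssim\E\sup_{x\in T}\sum_{v\in V}K(|g_v|,z^v(x)).
\]
\end{proposition}

\subsection{A covering lemma}
\begin{lemma}\label{cover}
For $S\subseteq V$ and an integer $L\ge1$, the set
\[
 \Big\{z(x):\ \supp x\subseteq S,\ \sum_{v\in S}\log(2+u_v(x)^2)\le L\Big\}
\]
has a Euclidean $4\sqrt L$-net with at most $e^{6L}$ points.
\end{lemma}
\begin{proof}
We may assume $V=S$. For a vector $\nu=(\nu_e)$ of nonnegative integers put $r(\nu)_v=\sum_{e\ni v}\nu_e$. Expanding the exponential, we get
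\[
 e^{\langle z(x),z(x')\rangle}=\sum_{r}c_r\,x^r(x')^r,\qquad
 c_r=\sum_{r(\nu)=r}\prod_e\frac{a_e^{2\nu_e}}{\nu_e!},
\]
where $r$ runs over multi-indices on $V$. Hence the vectors $\Phi(x)=e^{-\norm{z(x)}_2^2/2}(\sqrt{c_r}\,x^r)_r$ satisfy
\[
 \langle\Phi(x),\Phi(x')\rangle=e^{-\norm{z(x)-z(x')}_2^2/2}.
\]
Moreover, $\Phi(x)_r^2$ is the probability that $r(\nu)=r$ when the $\nu_e$ are independent Poisson variables with means $z_e(x)^2$. In that case $\E r(\nu)_v=u_v(x)^2$. Let $\Lambda=\{r:\sum_v\log(2+r_v)\le2L\}$. By the inequalities of Jensen and Markov, $\sum_{r\in\Lambda}\Phi(x)_r^2\ge1/2$ for every admissible $x$. Also
\[
 |\Lambda|\le e^{4L}\sum_r\prod_v(2+r_v)^{-2}\le e^{4L}.
\]
Suppose that $x^1,\dots,x^N$ are admissible and the points $z(x^k)$ are $4\sqrt L$-separated. The operator $\Sigma=\sum_k\Phi(x^k)\otimes\Phi(x^k)$ has the same norm as the Gram matrix of the $\Phi(x^k)$, so $\norm\Sigma\le1+Ne^{-8L}$. Therefore
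\[
 N/2\le\sum_{r\in\Lambda}\Sigma_{rr}\le e^{4L}+Ne^{-4L},
\]
and $N\le4e^{4L}\le e^{6L}$. A maximal separated set is the required net.
\end{proof}

\subsection{Estimation of nested sets}
Let $\mathcal I$ be a finite set with positive weights $w_\iota$, and write $w(U)=\sum_{\iota\in U}w_\iota$. Let $\Xi$ be a random subset of $\mathcal I$ whose elements are selected independently, and let $\Xi_1,\dots,\Xi_N$ be independent copies of $\Xi$.

\begin{lemma}\label{estimate}
Let $T$ be finite, and for $x\in T$ let $U_1(x)\subseteq\dots\subseteq U_N(x)\subseteq\mathcal I$. Let $\bx$ be a random element of $T$ independent of $(\Xi_k)$, and put $Y_k=U_k(\bx)\cup\Xi_k$. There are sets $\widehat U_k\subseteq\mathcal I$, with $\widehat U_k$ a function of $Y_1,\dots,Y_k$, such that
\[
 \sum_{k=1}^N2^{-k}\,\E\,w\big(U_k(\bx)\triangle\widehat U_k\big)\le2\,\E\max_{x\in T}\sum_{k=1}^N2^{-k}w(U_k(x)\cap\Xi).
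\]
\end{lemma}
\begin{proof}
Put
\[
 P_j(x)=w(U_j(\bx)\triangle Y_j)-w(U_j(x)\triangle Y_j),\qquad Q_j(x)=2w(U_j(x)\cap\Xi_j).
\]
Considering separately the elements inside and outside $\Xi_j$, we see that
$Q_j(x)-P_j(x)\ge w(U_j(\bx)\triangle U_j(x))$. For $0\le k\le N$ let
\[
 M_k=\max_{x\in T}\Big[\sum_{j\le k}2^{-j}P_j(x)+\sum_{j>k}2^{-j}Q_j(x)\Big],
\]
and let $x_k$ be the first maximizer in a fixed ordering of $T$. Testing $M_{k-1}$ at $x_k$ gives
\[
 M_{k-1}\ge M_k+2^{-k}w(U_k(\bx)\triangle U_k(x_k)).
\]
Since $P_j(\bx)=0$, we have $M_N\ge0$. Thus $\sum_k2^{-k}w(U_k(\bx)\triangle U_k(x_k))\le M_0$.

The first term of $P_j(x)$ does not depend on $x$, so $x_k$ is a function of $(Y_j)_{j\le k}$ and $(\Xi_j)_{j>k}$. The latter sets are independent of $\bx$ and $(Y_j)_{j\le k}$. For each $k$ we may therefore fix their values so that the mean error of $\widehat U_k=U_k(x_k)$ does not increase.

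It remains to show that $\E M_0$ does not decrease when all the $\Xi_k$ are replaced by one set $\Xi$. We make the replacement for one $\iota\in\mathcal I$ at a time, conditionally on the others. As a function of $\eta_k=\one_{\{\iota\in\Xi_k\}}$, the maximum has the form
\[
 \Psi(\eta)=\max_x\Big[c(x)+\sum_{k\ge k(x)}\alpha_k\eta_k\Big],\qquad\alpha_k>0,
\]
because the sets $U_k(x)$ are nested. Put $\tau_k=\sum_{j\ge k}\alpha_j$ and $\Theta=\Psi(1,\dots,1)-\Psi(0)\in[0,\tau_1]$. Put also $\beta_k=\min\{\Theta,\tau_k\}-\min\{\Theta,\tau_{k+1}\}\in[0,\alpha_k]$. Then $\sum_k\beta_k=\Theta$ and
\[
 \Psi(0)-c(x)\ge(\tau_{k(x)}-\Theta)_+=\sum_{k\ge k(x)}(\alpha_k-\beta_k).
\]
Hence $\Psi(\eta)\le\Psi(0)+\sum_k\beta_k\eta_k$. The right side has mean $\E\Psi(\eta_1,\dots,\eta_1)$.
\end{proof}

\subsection{Proof of Proposition \ref{poly}}
Denote the expectation on the right side of the proposition by $\Gamma$. We may assume that $T$ is finite and, after scaling the coefficients, that $u_v(x)<1$ for all $v$ and $x\in T$. By \eqref{Kprop}, $\sum_vu_v(x)\lesssim\Gamma$ on $T$. Let $\bx=\bx(\eps)$ maximize $\langle\eps,z(x)\rangle$ over $T$. Take $N$ so large that every nonzero $|z_e(x)|$, $x\in T$, is at least $2^{-N}$. Put
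\[
 \psi_{k,v}(x)=\sum_{e\ni v}\min\{1,4^kz_e(x)^2\}.
\]
Then $\psi_{k-1,v}\le\psi_{k,v}\le4\psi_{k-1,v}$ and $\psi_{k,v}\le4^ku_v^2$. An omitted argument is understood to be $\bx$.

\smallskip
\noindent\emph{The active coordinates.}
Apply Lemma~\ref{estimate} to the pairs $(v,l)$ with $v\in V$ and $0\le l\le\log_2|\mathcal E|$. The pair $(v,l)$ has weight $2^l$ and is selected with probability $\exp(-2^l)$, the sets $\Xi_k$ are independent of $\eps$, and
\[
 U_k(x)=\{(v,l):\psi_{k,v}(x)\ge2^l\}.
\]
Let $h_v$ be the largest $2^l$ with $(v,l)\in\Xi$, or $0$ if there is none. Then
\[
 w(U_k(x)\cap\Xi)\le2\sum_v\min\{h_v,\psi_{k,v}(x)\}.
\]
For any decomposition $z^v(x)=b'+b''$,
\[
 \min\{h_v,\psi_{k,v}(x)\}\le2\sum_e\min\{1,4^k(b_e')^2\}+2\min\{h_v,4^k\norm{b''}_2^2\}.
\]
Since $\sum_k2^{-k}\min\{h,4^kt^2\}\le4\sqrt h\,|t|$, we obtain
\[
 \sum_k2^{-k}\min\{h_v,\psi_{k,v}(x)\}\le8K(\sqrt{h_v},z^v(x)).
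\]
The $h_v$ are independent and $\prob(h_v>t)\le\min\{3/5,2e^{-t}\}$ for $t\ge0$, so $h_v$ is stochastically dominated by $Cg_v^2$. By \eqref{Kprop}, the errors $\delta_k=w(U_k(\bx)\triangle\widehat U_k)$ satisfy $\sum_k2^{-k}\E\delta_k\lesssim\Gamma$. Define
\[
 \Delta_k=\sum_v\log(1+4^ku_v^2)+\sum_{1\le j\le k}\delta_j\qquad(0\le k\le N).
\]
This sequence is nondecreasing. As $\sum_k2^{-k}\log(1+4^ku^2)\lesssim u$,
\begin{equation}\label{budget}
 \sum_{k=0}^N2^{-k}\E\Delta_k\lesssim\Gamma.
\end{equation}
Let $S_0=\varnothing$, and let $S_k$ be the set of $v$ such that $(v,l)\in\widehat U_j$ for some $l$ and some $j\le k$. These sets increase, $S_k$ is a function of $Y_{\le k}=(Y_1,\dots,Y_k)$, and
\begin{equation}\label{active}
 |S_k|+\sum_{v\notin S_k}\psi_{k,v}\lesssim\Delta_k .
\end{equation}
Indeed, an element of $S_k$ either satisfies $4^ku_v^2\ge1$ or contributes at least $1$ to some $\delta_j$ with $j\le k$. If $v\notin S_k$, then $\psi_{k,v}$ is at most $\min\{1,4^ku_v^2\}$ plus the weight of the pairs $(v,l)\in U_k(\bx)$, and all these pairs are counted in $\delta_k$.

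\smallskip
\noindent\emph{The information in the observations.}
Given $\eps$ and $Y_{\le k-1}$, the parts of $Y_k$ over distinct $v$ are independent. The part over $v$ has law $\mu_{n_v}$. Here $n_v$ is the number of $l$ with $2^l\le\psi_{k,v}$, and $\mu_n$ is the law $\mu_0$ of the part of $\Xi$ over $v$, conditioned to contain all $l<n$. We have
\[
 D(\mu_{n_v}\|\mu_0)=2^{n_v}-1\le8\psi_{k-1,v}.
\]
If $\bar\mu$ is the mixture of the $\mu_n$ with weights proportional to $2^{-n}$, then
\[
 D(\mu_{n_v}\|\bar\mu)\le(n_v+1)\log2\lesssim1+\log(1+4^ku_v^2).
\]
In \eqref{reference} use the product measure with factors $\bar\mu$ for $v\in S_{k-1}$ and $\mu_0$ for $v\notin S_{k-1}$. By \eqref{active},
\begin{equation}\label{info}
 I(\eps;Y_k\mid Y_{\le k-1})\lesssim\E\Delta_k.
\end{equation}

\smallskip
\noindent\emph{Discretization.}
Put $\bx_k=\bx\one_{S_k}$ and $L_k=\lceil\sum_{v\in S_k}\log(2+4^ku_v^2)\rceil$, so that $L_k\lesssim\Delta_k$. If $S_k=\varnothing$, put $\hat z_k=0$. Otherwise note that $u_v(\bx_k)\le u_v(\bx)$, and choose $2^k\hat z_k$ from the net of Lemma~\ref{cover} for $S_k$, $L_k$ and the coefficients $2^ka_e$. We can do this so that
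\begin{equation}\label{approx}
 2^k\norm{\hat z_k-z(\bx_k)}_2\le4\sqrt{L_k}.
\end{equation}
Given $S_k\neq\varnothing$, consider the measure that picks $L\ge1$ with probability $2^{-L}$ and then a uniform point of the corresponding net. By \eqref{reference}, $H(\hat z_k\mid Y_{\le k})\le7\E L_k$. With \eqref{info} this gives
\begin{equation}\label{totalinfo}
 I(\eps;\hat z_{k-1},\hat z_k)\lesssim\sum_{j\le k}\E\Delta_j .
\end{equation}

\smallskip
\noindent\emph{Summation over the scales.}
The function $\phi(t)=\min\{|t|,t^2\}$ satisfies $\log\cosh t\le\phi(t)$ and $\phi(s+t)\le4\phi(s)+4t^2$. Let $k(e)\ge1$ be the first $k$ with $e\subseteq S_k$, or $N+1$ if there is none. The vector $z(\bx_k)-z(\bx_{k-1})$ has coordinates $z_e\one_{\{k(e)=k\}}$. Apply \eqref{gibbs} to $2^k\langle\eps,\hat z_k-\hat z_{k-1}\rangle$. By \eqref{approx} and \eqref{totalinfo}, for $1\le k\le N$,
\[
 \E\langle\eps,\hat z_k-\hat z_{k-1}\rangle\le C2^{-k}\sum_{j\le k}\E\Delta_j+4\,\E\sum_{k(e)=k}\min\{|z_e|,2^kz_e^2\}.
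\]
By the choice of $N$, $\norm{z(\bx)-z(\bx_N)}_1=\sum_{k(e)=N+1}\min\{|z_e|,2^{N+1}z_e^2\}$. Also $\norm{z(\bx_N)-\hat z_N}_1\to0$ uniformly as $N\to\infty$, because $L_N=O(N)$. For $|t|\le1$ and $k\ge1$,
\[
 \min\{|t|,2^kt^2\}\le2\sum_{j=0}^{k-1}2^{-j}\min\{1,4^jt^2\},
\]
as is seen from the largest $j<k$ with $2^j|t|\le1$. If $j<k(e)$, then $e$ contains some $v\notin S_j$. Consequently,
\[
 \sum_e\min\{|z_e|,2^{k(e)}z_e^2\}\le2\sum_{j=0}^N2^{-j}\sum_{v\notin S_j}\psi_{j,v}\lesssim\sum_{j=0}^N2^{-j}\Delta_j.
\]
Adding these estimates and using \eqref{budget}, we get $\E\langle\eps,z(\bx)\rangle\le C\Gamma+o(1)$. Let $N\to\infty$.\qed

\subsection{The two-sided estimates}
Apply Proposition~\ref{poly} with $V$ the set of lines of $A$, $\mathcal E$ the set of pairs $\{i,j\}$ of a row and a column, and $T=B_{F^*}\times B_E$. Unconditionality gives
\[
 \E\norm{A\circ\eps}_{E\to F}\lesssim\widetilde\Gamma_1+\widetilde\Gamma_2 .
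\]
Next list each pair $N$ times, with coefficient $a_{ij}/\sqrt N$, and use $K(t,b)\le t\norm b_2$. As $N\to\infty$, the central limit theorem and Fatou's lemma give $\E\norm{G_A}_{E\to F}\lesssim\Gamma_1+\Gamma_2$.

For the lower bounds it suffices, by duality, to treat $\Gamma_1$ and $\widetilde\Gamma_1$. Write $z^i$ for the rows of a matrix $z$. For any bounded set $Z'$ of matrices,
\begin{equation}\label{rows}
 \E\sup_{z\in Z'}\sum_i|g_i|\norm{z^i}_2\le\sup_{z\in Z'}\sum_i\norm{z^i}_2+2\,\E\sup_{z\in Z'}\sum_{i,j}g_{ij}z_{ij}.
\end{equation}
To see this, center the $|g_i|$ and symmetrize. This produces $2\E\sup\sum_ig_i\norm{z^i}_2$. Then apply the Sudakov--Fernique inequality to the $1$-Lipschitz map $z\mapsto(\norm{z^i}_2)_i$.

Let $Z=\{(a_{ij}x_jy_i):x\in B_E,\ y\in B_{F^*}\}$. For $X=G_A$ or $X=A\circ\eps$, the inequalities of Jensen and Khintchine give
\begin{equation}\label{meanpart}
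 \sup_{z\in Z}\sum_i\norm{z^i}_2=\sup_{x\in B_E}\norm{(\sigma_i(x))_i}_F\lesssim\E\norm X_{E\to F}.
\end{equation}
Taking $Z'=Z$ in \eqref{rows} proves $\Gamma_1\lesssim\E\norm{G_A}_{E\to F}$.

Put $M=\E\norm{A\circ\eps}_{E\to F}=\E\sup_{z\in Z}\langle\eps,z\rangle$. By the theorem of Bednorz and Lata\l a \cite{BL}, each $z\in Z$ can be written as $z'+z''$, where $\norm{z'}_1\lesssim M$ and the set $Z''$ of all the $z''$ satisfies $\E\sup_{Z''}\langle g,z''\rangle\lesssim M$. By \eqref{meanpart}, $\sum_i\norm{(z'')^i}_2\lesssim M$ on $Z''$. Since
\[
 \sum_iK(|g_i|,z^i)\le\norm{z'}_1+\sum_i|g_i|\norm{(z'')^i}_2,
\]
inequality \eqref{rows} for $Z''$ yields $\widetilde\Gamma_1\lesssim M$. This proves (i).

For (ii), symmetrization gives $\E\norm X\asymp\E\norm{X\circ\eps}$ with $\eps$ independent of $X$. Apply (i) conditionally on $X$.\qed

\section{Proof of Theorem \ref{sharp}}
By Theorem~\ref{main} we have to bound $\Gamma_1$ and $\Gamma_2$. Transposition replaces $(p,q)$ by $(q',p')$. It interchanges $\Gamma_1$ with $\Gamma_2$, $D_1$ with $D_2$ and $b$ with $d$, and it preserves $s$.

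\subsection{The case $q<p$}
For a set $I$ of rows let $\nu(I)=\sup_{x\in B_p}\norm{(\sigma_i(x))_{i\in I}}_q$. Let $I_1,\dots,I_N$ be disjoint, with nonnegative maximizers $x^1,\dots,x^N$, and let $c\in B_p^N$ be nonnegative. The coordinatewise maximum $x=\max_kc_kx^k$ lies in $B_p$, and $\sigma_i(x)\ge c_k\sigma_i(x^k)$. Hence $\norm{(c_k\nu(I_k))_k}_q\le D_1$. Optimizing over $c$ gives
\[
 \sum_k\nu(I_k)^s\le D_1^s.
\]
The set $J_t=\{i:|g_i|>t\}$ contains each row independently with some probability $\delta\le e^{-t^2/2}$. One can construct $\lfloor1/\delta\rfloor$ disjoint random sets, each distributed as $J_t$. Thus $\E\nu(J_t)^s\le2\delta D_1^s$, and
\[
 \Gamma_1\le\int_0^\infty\E\nu(J_t)\,dt\le2D_1\int_0^\infty e^{-t^2/(2s)}\,dt\lesssim\sqrt s\,D_1.
\]
Transposition completes the proof of \eqref{below}.

\subsection{Random multipliers of positive matrices}
\begin{lemma}\label{multiplier}
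Let $1<\alpha\le\beta<\infty$ and $\Lambda_i=\log(i+1)$. Let $B$ be a nonnegative matrix whose nonzero rows $B_i$ satisfy $\Lambda_i\ge\alpha'$ and $\norm{B_i}_{\alpha'}\le1/\Lambda_i$. Then
\[
 \E\norm{\operatorname{diag}(g_i^2)B}_{\alpha\to\beta}\lesssim\beta\norm B_{\alpha\to\beta}+1.
\]
\end{lemma}
\begin{proof}
We ignore the zero rows and write $\norm B=\norm B_{\alpha\to\beta}$. An \emph{item} is a pair $\iota=(i,\lambda)$, where $\lambda\in[1,4\Lambda_i]$ is a power of two. Put $\eta_\iota=\one_{\{g_i^2\ge\lambda\}}$. Then
\[
 g_i^2\le1+(g_i^2-4\Lambda_i)_++2\Big(\sum_\lambda\lambda^\beta\eta_{(i,\lambda)}\Big)^{1/\beta}.
\]
The first two terms contribute at most $\norm B+2\sum_i(i+1)^{-2}$ to the mean norm. It therefore suffices to prove the following. If $w$ is a function of $(\eta_\iota)$ with values in the nonnegative part of $B_\alpha$, and $f_i=\langle B_i,w\rangle$, then
\begin{equation}\label{target}
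 \E\sum_\iota\lambda^\beta\eta_\iota f_i^\beta\le C^\beta(\beta^\beta\norm B^\beta+1).
\end{equation}
Note that $f_i\le1/\Lambda_i$, that $\sum_if_i^\beta\le\norm B^\beta$, and that $\sum_\lambda\lambda^{\beta-1}e^{-\lambda/8}\le(C\beta)^\beta$.

\smallskip
\noindent\emph{An exploration of $w$.}
A \emph{query} is a pair $(\iota,\theta)$ with $\theta=2^{-k}/\Lambda_i$ and $0\le k\le N$. Here $N$ is so large that $2^{-N}/\Lambda_i$ is below every nonzero value of $f_i$. The \emph{price} of the query is $\lambda^{\beta-1}\theta^\beta$. Number the queries so that their prices $\pi_1,\pi_2,\dots$ are nonincreasing. Initially all items are open and $\mathcal F_0$ is trivial.

At the $t$-th query $(\iota,\theta)$ we do nothing if $\iota$ is already closed. Otherwise define $\ell\in(-\infty,\infty]$ by $\E(f_i\mid\mathcal F_{t-1})=\theta e^{-\ell}$.
\begin{itemize}
\item If $\ell<4+\lambda/(8\beta)$, we close $\iota$ and reveal nothing.
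\item Otherwise we reveal whether $f_i\ge\theta$, and close $\iota$ if so.
\end{itemize}
Let $\mathcal F_t$ be generated by everything revealed so far, and let $H_t$ be the conditional entropy, given $\mathcal F_{t-1}$, of what is revealed at time $t$.

If $\iota$ is open when $(\iota,\theta)$ is reached, then $f_i\le2\theta$. Let $\theta_\iota$ be the value of $\theta$ at which $\iota$ is closed, or $0$ if it stays open. Then $f_i\le2\theta_\iota$. An item is closed at most once, so the conditional Jensen inequality gives
\begin{equation}\label{stopped}
 \E\theta_\iota^\beta\le e^{4\beta+\lambda/8}\,\E f_i^\beta.
\end{equation}
For a fixed set $S$ of items,
\[
 \log\E\exp\Big(\frac18\sum_{\iota\in S}\lambda\eta_\iota\Big)\le\sum_{\iota\in S}e^{-\lambda/4}.
\]
Indeed, the rows are independent, in each row the sum is at most twice its largest term, and $\prob(\eta_\iota=1)\le e^{-\lambda/2}$. Apply \eqref{gibbs} to the set of items closed by queries of price greater than $\tau$. This set has entropy at most $\sum_{\pi_t>\tau}H_t$. Integrating over $\tau>0$ and using \eqref{stopped}, we obtain
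\begin{equation}\label{priced}
\begin{split}
 \frac18\E\sum_\iota\lambda^\beta\eta_\iota\theta_\iota^\beta
 &\le\sum_t\pi_tH_t+\sum_\iota\lambda^{\beta-1}e^{-\lambda/4}\E\theta_\iota^\beta\\
 &\le\sum_t\pi_tH_t+(C\beta)^\beta\norm B^\beta.
\end{split}
\end{equation}

\smallskip
\noindent\emph{The cost of the exploration.}
Suppose that an answer is revealed at time $t$ and that $\varrho=\prob(f_i\ge\theta\mid\mathcal F_{t-1})>0$. Its entropy is at most $\varrho\log(e/\varrho)\le\varrho\log(1/\kappa)+\kappa$ for every $\kappa>0$. With $\kappa=\max\{e^{-3\beta\ell},(i+1)^{-2}\}$, this is at most
\begin{equation}\label{three}
 \varrho\min\{3\beta\ell,2\Lambda_i\}+e^{-3\beta\ell}+(i+1)^{-2}.
\end{equation}
The third term contributes at most $C^\beta$ to $\sum_t\pi_tH_t$, because the prices of the queries in one row add up to at most $C^\beta$. For the second term we have
\[
 e^{-3\beta\ell}\le e^{-\lambda/8}\theta^{-2\beta}\,\E\big(f_i^{2\beta}\one_{\{f_i\le2\theta\}}\mid\mathcal F_{t-1}\big).
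\]
Multiply by the price and sum over $\theta\ge f_i/2$, then over $\lambda$ and $i$. The contribution is at most $(C\beta)^\beta\norm B^\beta$.

Since $\lambda\le4\Lambda_i$, $\Lambda_i\theta\le1$, $\alpha\le\beta$ and $1/\Lambda_i\le\alpha-1$, the first term of \eqref{three} multiplied by $\pi_t$ is at most
\begin{equation}\label{first}
 C^\beta\varrho\,(\Lambda_i\theta)^\alpha\min\{(\alpha-1)\ell,1\}.
\end{equation}
We compare this with the growth of $\norm{w_t}_\alpha^\alpha$, where $w_t=\E(w\mid\mathcal F_t)$. Let $v=w_{t-1}$, and let $u$ be the value of $w_t$ after a positive answer. Then $\langle B_i,u\rangle\ge\theta$ and $\langle B_i,v\rangle=\theta e^{-\ell}$. The set $J=\{j:u_j>e^\ell v_j/2\}$ therefore satisfies $\langle B_i,u\one_J\rangle\ge\theta/2$, and so $\norm{u\one_J}_\alpha\ge\Lambda_i\theta/2$. For $j\in J$, using $\alpha\le e^{\alpha-1}$ and $\ell\ge4$,
\[
 u_j^\alpha-v_j^\alpha-\alpha v_j^{\alpha-1}(u_j-v_j)\ge u_j^\alpha\big(1-(ev_j/u_j)^{\alpha-1}\big)\ge u_j^\alpha\big(1-e^{-(\alpha-1)\ell/2}\big).
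\]
By convexity the left side is nonnegative for every $j$ and for either answer. Its linear part has conditional mean zero. Hence \eqref{first} is at most
\[
 C^\beta\,\E\big(\norm{w_t}_\alpha^\alpha-\norm{w_{t-1}}_\alpha^\alpha\mid\mathcal F_{t-1}\big).
\]
These increments are nonnegative for every $t$, and their expectations add up to at most $1$. Now \eqref{target} follows from \eqref{priced}.
\end{proof}

\subsection{The case $p\le q$}
We always have $\Gamma_1\le D_1\E\max_i|g_i|\lesssim\sqrt{\Log m}\,D_1$, and similarly for $\Gamma_2$. This accounts for the minima in \eqref{above} and for infinite exponents. We also use the standard bound $\mathcal L(u)\lesssim\E\max_ju_j|g_j|$.

For $q<\infty$, the variable $\norm{(a_{ij}g_i)_i}_q$ has mean at most $\gamma_qD_1$ and is a $b_j$-Lipschitz function of $(g_i)$. By Gaussian concentration, the probability that one of these variables exceeds $\gamma_qD_1+t\mathcal L(b)$ is at most $\sum_j(j+1)^{-t^2/2}$. Thus
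\begin{equation}\label{columns}
 \E\max_j\norm{(a_{ij}g_i)_i}_q\lesssim\sqrt q\,D_1+\mathcal L(b).
\end{equation}
If $p\le\min\{2,q\}$, then $\sigma_i(x)\le\norm{(a_{ij}x_j)_j}_p$, and Minkowski's inequality shows that $\Gamma_1$ equals the left side of \eqref{columns}. When $p\le2\le q$, this applies to both $A$ and $A^t$. In that range $b_j$ and $d_i$ are the largest moduli in the corresponding lines, so $\mathcal L(b)+\mathcal L(d)\lesssim\E\max_{i,j}|a_{ij}g_{ij}|$. This proves \eqref{above} for $p\le2\le q$.

By transposition it remains to consider $2<p\le q$. The preceding paragraph, applied to $A^t$, gives $\Gamma_2\lesssim D_2+\mathcal L(d)$. It follows that
\begin{equation}\label{Lb}
 \mathcal L(b)\lesssim\E\max_jb_j|g_j|\le\Gamma_2\lesssim D_2+\mathcal L(d).
\end{equation}
To bound $\Gamma_1$ we may assume $q<\infty$. Put $\alpha=p/2$, $\beta=q/2$ and $m_0=\lceil e^{\alpha'}\rceil$, and order the rows so that $(d_i)$ is nonincreasing. Note that $d_i$ is the $\ell_{2\alpha'}$ norm of the $i$-th row and that $1/(2\alpha')=1/2-1/p$. Write $A=A'+A''+A'''$, where $A'$ consists of the rows $i>m_0$, and $A''$ consists of the $m_0^2$ entries of largest modulus in each of the first $m_0$ rows.

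We have $\Gamma_1(A')=\E\norm{\operatorname{diag}(g_i^2)(A'\circ A')}_{\alpha\to\beta}^{1/2}$. Lemma~\ref{multiplier}, applied to $A'\circ A'/\mathcal L(d)^2$, gives
\[
 \Gamma_1(A')\lesssim\sqrt q\,D_1+\mathcal L(d).
\]
The matrix $A''$ has at most $m_0^3$ nonzero columns. On these coordinates $\norm x_2\le m_0^{3/(2\alpha')}\norm x_p\lesssim\norm x_p$. Hence $\Gamma_1(A'')$ is at most a constant times the left side of \eqref{columns}.

A row of $A'''$ has $\ell_{p'}$ norm at most $D_2$ and entries of modulus at most $D_2m_0^{-2/p'}$. Since $1/p'-1/(2\alpha')=1/2$, its $\ell_{2\alpha'}$ norm is at most $D_2/m_0$. Summing over the first $m_0$ rows gives $\Gamma_1(A''')\le D_2$.

As $\Gamma_1$ is subadditive, these bounds and \eqref{Lb} give $\Gamma_1\lesssim\sqrt q\,D_1+D_2+\mathcal L(d)$.\qed

\section{Proof of Theorem \ref{signs}}
If $p=1$ or $q=\infty$, then $\norm{A\circ\eps}_{p\to q}$ is constant and equals $D_1$ or $D_2$. It dominates all three terms, so the assertion is clear. Assume $1<p\le2\le q<\infty$, and normalize $D_1+D_2=1$.

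We use two facts about Rademacher sums. By \cite{Hi}, $\norm{\sum b_k\eps_k}_{L_r}\asymp K(\sqrt r,b)$ for $r\ge1$. By \cite{MS}, there is an absolute $c_0\ge1$ such that
\begin{equation}\label{tail}
 \prob\Big(\sum b_k\eps_k\ge K(t,b)/c_0\Big)\ge c_0^{-1}e^{-c_0t^2}\qquad(t>0).
\end{equation}
For a set $S$ of lines let $\rho(S,r)$ be the supremum of $\norm{A\circ\zeta}_{p\to q}$ over the matrices $\zeta$ that vanish on $S$ and satisfy $|\zeta_{ij}|\le1$ and $\sum\zeta_{ij}^2\le r$. By \eqref{Kdef},
\[
 R_{p,q}(A)\asymp R:=\max_{k\ge0}\min_{|S|\le k}\rho(S,\Log k).
\]
Also $\rho(S,\lambda r)\le\sqrt\lambda\,\rho(S,r)$ for $\lambda\ge1$.

\subsection{The lower bound}
By \eqref{meanpart} and duality, $\E\norm{A\circ\eps}_{p\to q}\gtrsim1$. We may thus assume that $R$ exceeds a large constant depending on $p,q$. Let $k$ attain the maximum defining $R$. The $\ell_p\to\ell_q$ norm is at most the spectral norm, so $R\le\sqrt{\Log k}$ and $k$ is large.

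Let $\zeta$ be admissible for $\rho(S,\log k)$, and consider its entries of modulus at most $k^{-1/8}$. Those with $|a_{ij}|\le(\log k)^{-1/2}$ give a part of $A\circ\zeta$ of Hilbert--Schmidt norm at most $1$. Each line contains at most $(\log k)^{\max\{p',q\}/2}$ of the others, so they give a part of spectral norm at most $C_{p,q}$. Discard both parts. We conclude that for each $|S|\le k$ there is an admissible $\zeta$ with at most $k^{1/4}\log k$ nonzero entries and $\norm{A\circ\zeta}_{p\to q}\ge R/2$.

Choosing such matrices successively, we find $\lceil\sqrt k\rceil$ of them on pairwise disjoint sets of lines. The corresponding submatrices of $A\circ\eps$ are independent. By \eqref{tail} with $t^2=(\log k)/(2c_0)$, and by \eqref{Kprop}, each has norm at least $cR$ with probability at least $c_0^{-1}k^{-1/2}$. Hence $\E\norm{A\circ\eps}_{p\to q}\gtrsim R$.

\subsection{Heavy sets of rows}
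By Theorem~\ref{main} and transposition, it remains to prove $\widetilde\Gamma_1\lesssim_{p,q}1+R$. Put $h_i=1+g_i^2$ and $h(U)=\sum_{i\in U}h_i$. By \eqref{Kdef},
\begin{equation}\label{reduction}
 \widetilde\Gamma_1\le\E\sup_{\zeta\in\mathcal Z}\norm{A\circ\zeta}_{p\to q},\qquad
 \mathcal Z=\Big\{\zeta:\ |\zeta_{ij}|\le1,\ \sum_j\zeta_{ij}^2\le h_i\Big\}.
\end{equation}
We shall split $A\circ\zeta$ into a block diagonal matrix controlled by $R$ and a remainder of bounded norm.

For a column $j$ and $k\ge0$ let $N_{j,k}=\{i:2^{-k-1}<|a_{ij}|\le2^{-k}\}$, $n_{j,k}=|N_{j,k}|$ and $N_j=\bigcup_kN_{j,k}$. Then $\sum_k2^{-kq}n_{j,k}\le2^q$. For $U\subseteq N_j$ put $u_k=|U\cap N_{j,k}|$ and
\[
 \ell_j(U)=\sum_{k:\,u_k>0}\Big(k+1+u_k\log\frac{en_{j,k}}{u_k}\Big),\qquad f_j(U)=h(U)-100\,\ell_j(U).
\]
The function $\ell_j$ is a sum of concave functions of the $u_k$. Therefore
\[
 f_j(U\cup U')+f_j(U\cap U')\ge f_j(U)+f_j(U').
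\]
Let $\mathcal R'\subseteq\mathcal R$ be sets of rows, and let $U'$ and $U$ maximize $f_j$ over the subsets of $\mathcal R'\cap N_j$ and $\mathcal R\cap N_j$, respectively. The last inequality shows that $U\cup U'$ is also a maximizer for $\mathcal R$. So there is a largest maximizer $H_j(\mathcal R)$, and
\begin{equation}\label{heavy}
\begin{gathered}
 f_j(H_j(\mathcal R))\ge0,\qquad H_j(H_j(\mathcal R))=H_j(\mathcal R),\\
 H_j(\mathcal R')\subseteq H_j(\mathcal R)\quad\text{for }\mathcal R'\subseteq\mathcal R.
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{light}
 H_j(\mathcal R)=\varnothing\quad\Longrightarrow\quad\sum_{i\in\mathcal R}|a_{ij}|^qh_i^{q/2}\le C_q.
\end{equation}
Indeed, in this case $f_j<0$ on all nonempty subsets of $\mathcal R\cap N_j$. Hence the $u$-th largest value of $h_i$ on $\mathcal R\cap N_{j,k}$ is at most $100((k+1)/u+\log(en_{j,k}/u))$. The sum of $h_i^{q/2}$ over this set is then at most $C_q((k+1)^{q/2+1}+n_{j,k})$. Multiply by $2^{-kq}$ and sum over $k$.

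\subsection{Construction of the blocks}
For each $k$ choose $S_k$ attaining the minimum in the definition of $R$. Enumerate the lines as $v_1,v_2,\dots$ by listing $S_2,S_4,S_{16},\dots,S_{2^{2^l}},\dots$ without repetitions, followed by any remaining lines. If $k=2^{2^l}$ and $r>2k$, then $S_k\subseteq\{v_1,\dots,v_{r-1}\}$. Taking the largest such $k$, or $k=0$ when $r\le4$, we get
\begin{equation}\label{rank}
 \rho(\{v_1,\dots,v_{r-1}\},\Log r)\lesssim R\qquad(r\ge1).
\end{equation}

Fix $h$ and $\zeta\in\mathcal Z$. We partition the rows into groups $P_1,P_2,\dots$, some of which may be empty. Throughout, $\mathcal R$ denotes the current set of unused rows. At stage $r$ start with $P=\{v_r\}$ if $v_r$ is an unused row, and remove it from $\mathcal R$. Otherwise start with $P=\varnothing$. Put
\[
 w_j(P)=\one_{\{j=v_r\}}+\sum_{i\in P}|a_{ij}|^{p'}h_i,\qquad c_j(P)=\sum_{i\in P}\zeta_{ij}^2.
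\]
As long as there is a column $j$ for which $U=H_j(\mathcal R)$ is nonempty and
\begin{equation}\label{rule}
 w_j(P)\exp\big((h(U)+c_j(P))/100\big)\ge1,
\end{equation}
choose one such column and move $U$ from $\mathcal R$ to $P$. When there is none left, set $P_r=P$ and $\mathcal R_r=\mathcal R$. Let $\mathcal R_0$ be the set of all rows and $P_0=\varnothing$.

By \eqref{heavy}, once a column $j$ has been used, $H_j(\mathcal R)$ stays empty. So each column is used at most once. Let $r(j)$ be the first $r\ge0$ with $H_j(\mathcal R_r)=\varnothing$. If $j=v_r$, then \eqref{rule} holds throughout stage $r$, and thus $r(j)\le r$. The $r$-th \emph{block} is $P_r\times\{j:r(j)=r\}$. Distinct blocks share no lines, and the $r$-th block avoids $v_1,\dots,v_{r-1}$.

\subsection{The entries outside the blocks}
Let $M$ be the part of $A\circ\zeta$ outside the blocks. We show that
\begin{equation}\label{outside}
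 \norm M_{p\to q}\le C_{p,q}.
\end{equation}
Put $m_{ij}=|a_{ij}|h_i^{1/p'}|\zeta_{ij}|^{1-2/p'}$ for $i\notin P_{r(j)}$, with $0^0=1$, and $m_{ij}=0$ otherwise. H\"older's inequality and $\sum_j\zeta_{ij}^2\le h_i$ give $|(Mx)_i|\le\norm{(m_{ij}x_j)_j}_p$. By Minkowski's inequality,
\[
 \norm M_{p\to q}\le\max_j\norm{(m_{ij})_i}_q.
\]
Fix $j$ and write $H^r=H_j(\mathcal R_r)$. These sets decrease with $r$. Call $r$ \emph{critical} if $P_r$ meets $H^{r-1}$. Then $r\le r(j)$ and $H^r\ne H^{r-1}$, so the numbers $|H^r|$ are distinct for distinct critical $r$.

Let $\mathcal N$ be the union of the noncritical groups. We claim that $H=H_j(\mathcal N)$ is empty. If not, let $P_r$ be the first group meeting $H$. Then $H\subseteq\mathcal R_{r-1}$, so $H=H_j(H)\subseteq H^{r-1}$ and $r$ is critical. This contradicts $H\subseteq\mathcal N$. Since $m_{ij}\le|a_{ij}|h_i^{1/2}$, \eqref{light} gives $\norm{(m_{ij})_{i\in\mathcal N}}_q\le C_q$.

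If $r<r(j)$ is critical, then $H^r\ne\varnothing$, and \eqref{rule} fails for $j$ at the end of stage $r$. Thus
\[
 w_j(P_r)<\exp\big(-(|H^r|+c_j(P_r))/100\big).
\]
By $q\ge2$ and H\"older's inequality,
\[
 \norm{(m_{ij})_{i\in P_r}}_q\le w_j(P_r)^{1/p'}c_j(P_r)^{1/2-1/p'}\le C_p\,e^{-|H^r|/(100p')}.
\]
The sum of these bounds over the critical $r<r(j)$ is at most $C_p$. This proves \eqref{outside}.

\subsection{The weight of a block}
Consider rooted trees whose vertices are distinct lines, in which the children of a row are columns and the children of a column $j$ form a nonempty set $U_j\subseteq N_j$. Give such a tree the weight
\[
 \prod_{\text{rows }i}\Big(e^{h_i/8}\prod_{\text{children $j$ of $i$}}|a_{ij}|^{p'}h_i\Big)\prod_{\text{columns }j}e^{-4\ell_j(U_j)}.
\]
Let $W_r$ be $1$ plus the total weight of the trees with root $v_r$. It depends on $h$ but not on $\zeta$. We claim that
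\begin{equation}\label{trees}
 e^{h(P_r)/16}\le W_r,\qquad\E W_r\le3.
\end{equation}

For the first inequality assume $P_r\ne\varnothing$. Let $(j_t,U_t)$ be the steps of stage $r$, and let $P^t$ be the group just before step $t$. The columns $j_t$ are distinct, so
\[
 \sum_tc_{j_t}(P^t)\le\sum_{i\in P_r}\sum_j\zeta_{ij}^2\le h(P_r).
\]
Multiply the inequalities \eqref{rule} and $1\le e^{h(U_t)/25-4\ell_{j_t}(U_t)}$ over all $t$; the latter comes from \eqref{heavy}. Since $\frac1{16}+\frac1{50}+\frac1{25}<\frac18$, we get
\[
 e^{h(P_r)/16}\le e^{h(P_r)/8}\prod_tw_{j_t}(P^t)\,e^{-4\ell_{j_t}(U_t)}.
\]
If $v_r$ is a column, then necessarily $j_1=v_r$, with $w_{j_1}(P^1)=1$. Expanding the other factors $w_{j_t}(P^t)$ amounts to choosing a parent $i\in P^t$ for each $j_t$. Distinct choices give distinct trees with root $v_r$, and the terms of the expansion are their weights. This proves the first inequality.

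For the second we show, by induction on a bound for the height, that the expected total weight is at most $2$ for trees rooted at a given row, and at most $1/8$ for trees rooted at a given column. The rows of a tree are distinct, so its expected weight is the product of the expected factor of the root and the expected weights of the subtrees. We drop the requirement that the subtrees be disjoint. For a row $i$, since $\sum_j|a_{ij}|^{p'}\le1$, the total is at most
\[
 \E\,e^{h_i/8}\prod_j\big(1+|a_{ij}|^{p'}h_i/8\big)\le\E e^{h_i/4}=\sqrt2\,e^{1/4}<2.
\]
For a column $j$, since $\binom nu\le(en/u)^u$, it is at most
\[
 \sum_{\varnothing\ne U\subseteq N_j}2^{|U|}e^{-4\ell_j(U)}\le\prod_{k\ge0}\Big(1+e^{-4(k+1)}\sum_{u\ge1}(2e^{-3})^u\Big)-1<\frac18.
\]
This proves \eqref{trees}.

Put $W=\sum_rr^{-2}W_r$. Then $W\ge1$ and $\E W\le5$. For every $\zeta\in\mathcal Z$ and every $r$,
\[
 \sum_{i\in P_r}\sum_j\zeta_{ij}^2\le h(P_r)\le16\log(r^2W)\le32\,W\Log r.
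\]
By \eqref{rank}, the restriction of $A\circ\zeta$ to each block has norm at most $C\sqrt W R$. Since $p\le q$, the norm of a block diagonal matrix is the largest norm of its blocks. Together with \eqref{outside}, this gives
\[
 \sup_{\zeta\in\mathcal Z}\norm{A\circ\zeta}_{p\to q}\le C_{p,q}+C\sqrt W\,R.
\]
Taking expectations and using \eqref{reduction} completes the proof.\qed

\end{document}
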